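\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,parskip,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rr}{\mathfrak r}
\newcommand{\Sa}{\mathsf S}
\newcommand{\Pa}{\mathsf P}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\one}{\mathbf 1}

\title[Effective equidistribution in rank one]{Horocycles and affine mappings of translation surfaces:\\ effective equidistribution in rank one}
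\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be an $SL_2(\R)$-orbit closure of translation surfaces that has rank one. We prove an effective version of Ratner's equidistribution theorem on $\M$: every long horocycle segment equidistributes with a polynomial error, unless its initial surface carries an explicit, nearly horizontal obstruction. Expanding arcs and circles also equidistribute with a polynomial error. It follows that on a nonarithmetic lattice surface, \emph{every} infinite orbit of the affine group equidistributes at a polynomial rate and approximates every point with a uniform Diophantine exponent. We also obtain a power saving in the count of cylinders on every surface whose orbit closure is nonarithmetic of rank one. The proof combines a closing lemma based on Galois conjugates of periods with a projection theorem for families of lines.
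\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a translation surface of area one, with flat distance $d_\omega$ and area measure $\mu_\omega$. Each element $\phi$ of the group $\Aff^+_\omega$ of orientation-preserving affine homeomorphisms has a derivative $D\phi$ in $G:=SL_2(\R)$. When these derivatives form a lattice, $(X,\omega)$ is a {\it lattice surface}. It is {\it nonarithmetic} if the trace field of this lattice is not $\Q$. In that case the set $\Per$ of points with finite orbit is finite \cite{GHS}. Let $\Aff_T$ be the set of $\phi$ for which the operator norm $\|D\phi\|$ is at most $T$.

Judge and Southerland \cite{JS} showed that each lattice surface has an exponent $\alpha>0$ such that, for each $y$ and almost every $x$, the inequality $d_\omega(\phi(x),y)\le\|D\phi\|^{-\alpha}$ has infinitely many solutions. Their argument uses a mean ergodic theorem, so it gives no information about a prescribed $x$. Here we treat every point, and also every tuple of points. We write $\|f\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant of $f$.

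\begin{thm}\label{thm:affine}
Let $(X,\omega)$ be a nonarithmetic lattice surface and let $k\ge1$. There exists $\kappa>0$ such that for every $\mathbf x\in X^k$ with dense $\Aff^+_\omega$-orbit, every Lipschitz $f:X^k\to\R$, and every $T\ge2$,
$$
\Big|\frac1{|\Aff_T|}\sum_{\phi\in\Aff_T}f(\phi(\mathbf x))-\int f\,d\mu_\omega^{k}\Big|~\le~C_{\mathbf x}\,T^{-\kappa}\,\|f\|_\Lip .
$$
If $k=1$, then this holds for every $x\notin\Per$, with $C_x=C/d_\omega(x,\Per)$.
\end{thm}

\begin{coro}\label{cor:dio}
There exists $\alpha=\alpha(\omega,k)>0$ with the following property. If $\mathbf x$ is as above and $T\ge T_0(\mathbf x)$, then for every $\mathbf y\in X^k$ at least $T$ elements $\phi\in\Aff_T$ satisfy $\max_i d_\omega(\phi(x_i),y_i)\le T^{-\alpha}$.
\end{coro}

Both statements fail on a square-tiled surface, where points of Liouville type follow finite orbits for very long times. Thus a nonarithmetic lattice surface has no Liouville points.

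As in \cite{JS}, we regard the suspension of the affine action as an orbit closure of marked surfaces. This orbit closure has rank one, and our main results concern all orbit closures of rank one.

Consider a stratum of area one translation surfaces, and let $\Sigma$ be the set of zeros and marked points. We pass to a finite cover of the stratum which is a manifold and on which $\Sigma$ is labelled. By \cite{EMi,EMM}, each $G$-orbit closure is a properly immersed affine invariant manifold $\M$, and it carries an ergodic invariant probability measure $m$. We always work on the abstract manifold. In period coordinates, $\R_{>0}\M$ is modelled on $\T\oplus i\T$, where $\T\subset H^1(X,\Sigma;\R)$ is a flat subbundle defined over a smallest number field $\mathbf F$ \cite{Wr}. We call $\M$ {\it arithmetic} if $\mathbf F=\Q$.

Let $\rr$ be the kernel of the projection of $\T$ to $H^1(X;\R)$. It is a fixed Euclidean space, whose dimension we denote by $k$. The manifold $\M$ has {\it rank one} if
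$$
\T~=~\R\,[\Re\omega]\oplus\R\,[\Im\omega]\oplus\rr .
$$
Examples are the eigenform loci in genus two \cite{McM}, the Prym eigenform loci, and the spaces of marked points on, or branched covers of, a lattice surface.

Put $V:=\rr\times\rr=\R^2\otimes\rr$, on which $G$ acts through the factor $\R^2$. For $v=(v_1,v_2)\in V$, let $x+v$ be the endpoint of the straight path in period coordinates that starts at $x$ and adds $v_1+iv_2$, when this path exists. Then $g(x+v)=gx+gv$. For $R\ge2$, the collection $\V_R(x)$ of {\it obstruction vectors} of $x$ consists of
\begin{enumerate}[(i)]
\item the holonomy vectors in $\R^2$ of the saddle connections of $x$;
\item if $\M$ is nonarithmetic, the vectors $v\in\R^2\otimes\rr_\N^\perp\subset V$ with $x+v\in\N$, where $\N$ is a maximal proper affine invariant submanifold of $\M$ and $\rr_\N\subset\rr$ is the corresponding kernel;\footnote{There are finitely many such $\N$. See \cite{EFW}; this also comes out of the proof below.}
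\item if $\M$ is arithmetic, the periods in $\R^2$ of those classes in $H_1(X,\Sigma;\Z)$ whose restriction to $\T$ is nonzero and whose restriction to $\rr$ has norm at most $R$.
\end{enumerate}
Each obstruction vector has a horizontal part $v_1$ and a vertical part $v_2$, and $\V_R(gx)=g\V_R(x)$. Define
$$
\ell_R(x):=\min\Big(1,\inf_{v\in\V_R(x)}|v|\Big),\qquad
a_t:=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_s:=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
r_\theta:=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
We use the Riemannian metric on $\M$ for which the infinitesimal action of $\mathfrak{sl}_2(\R)\oplus V$ is an isometry onto each tangent space.

\begin{thm}\label{thm:ratner}
Suppose that $\M$ has rank one. There exists $A$ such that for every $x\in\M$, $R\ge2$ and $T\ge R^A$, at least one of the following holds.
\begin{enumerate}
\item For every Lipschitz $f:\M\to\R$,
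$$
\Big|\frac1T\int_0^Tf(u_sx)\,ds-\int f\,dm\Big|~\le~A\,R^{-1/A}\,\|f\|_\Lip .
$$
\item There exists $v\in\V_R(x)$ with $|v_1|\le R^A$ and $|v_2|\le R^A/T$.
\end{enumerate}
\end{thm}

The second alternative is needed because a horizontal obstruction vector persists along the whole orbit. Theorems \ref{thm:affine} and \ref{thm:ratner} will both be deduced from

\begin{thm}\label{thm:arcs}
Suppose that $\M$ has rank one. There exists $A$ such that if $x\in\M$, $R\ge2$ and $t\ge A\log(R/\ell_R(x))$, then for every Lipschitz $f:\M\to\R$ both
$$
\frac12\int_{-1}^1f(a_tu_sx)\,ds\qquad\text{and}\qquad\frac1{2\pi}\int_0^{2\pi}f(a_tr_\theta x)\,d\theta
$$
differ from $\int f\,dm$ by at most $A\,R^{-1/A}\,\|f\|_\Lip$.
\end{thm}

If $\M$ is nonarithmetic, then $\ell_R$ does not depend on $R$. The error is then $O_x(e^{-t/A^2})$ for every $x$ with dense orbit.

\begin{coro}\label{cor:count}
Suppose that the orbit closure of $x$ has rank one, and that either it is nonarithmetic or the periods of $x$ are algebraic. There exist $c$ and $\kappa>0$ such that the number of cylinders on $x$ of circumference at most $T$ is $cT^2+O(T^{2-\kappa})$. The same holds for saddle connections.
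\end{coro}

The corollary covers every genus two eigenform of nonsquare discriminant and every branched cover of a nonarithmetic lattice surface. In particular, it covers billiards in the non-lattice isosceles triangles with apex angle $2\pi/n$, $n\ge5$ odd, which were studied in \cite{EMMo}.

Our exponents depend on compactness arguments, and we do not compute them.

\begin{quest}
What is the best exponent $\alpha$ in Corollary \ref{cor:dio}?
\end{quest}

The proof of Theorem \ref{thm:arcs} has three stages. First, a closing lemma shows that no linear coordinate on $\rr$ is concentrated near one value along an expanded arc. Otherwise some integral homology class would stay short, together with its Galois conjugates, for a long time. Second, a projection theorem raises the dimension of the arc transverse to the $G$-orbits until it is nearly full. Third, the spectral gap converts nearly full dimension into equidistribution.

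\subsection{Horocycles in moduli space}
Qualitative analogues of Ratner's theorems were proved for branched covers of lattice surfaces by Eskin, Marklof and Morris \cite{EMMo}, and for genus two eigenforms by Calta and Wortman \cite{CW} and by Bainbridge, Smillie and Weiss \cite{BSW}. Chaika, Weiss and Ygouf \cite{CWY} treated rank one with $k=1$, and the spaces obtained from these by adding marked points. These results give no rate. In the rank two stratum $\mathcal H(1,1)$ the analogues of Ratner's theorems are false \cite{CSW}.

On the quantitative side, Nevo, R\"uhr and Weiss \cite{NRW} obtained a power saving in the counting problem for almost every surface. Sanchez \cite{San} proved effective equidistribution for measures assumed to have large dimension. In genus two, Rached \cite{Rac} proved a separation result for horocycle orbits, and Tang \cite{Tan} proved effective density near Teichm\"uller curves.

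\subsection{Homogeneous dynamics}
For a torus with marked points, $\M$ is an open subset of a homogeneous space. Effective results in that setting appear in \cite{Str,SV,Kim}. The form of Theorems \ref{thm:ratner} and \ref{thm:arcs}, and the passage from arcs to orbits, follow Lindenstrauss, Mohammadi and Wang \cite{LMW}. The division into three stages also comes from homogeneous dynamics \cite{BFLM,LMW,BH}. There the second stage uses descendants of Bourgain's projection theorem \cite{Bou}, and the third goes back to Venkatesh \cite{Ven}.

In our setting $\M$ is generally not homogeneous, and for $k\ge2$ the transverse representation $V$ has a continuum of subrepresentations. (Compare \cite{LMY}, where the transverse representation is also reducible.) The new ingredients that address these two points are Propositions \ref{prop:closing} and \ref{prop:lines}.

\subsection{Organization}
Section \ref{sec:lines} contains the projection theorem, which involves no dynamics. Section \ref{sec:geometry} collects the local geometry and recurrence properties of $\M$. In Section \ref{sec:growth} we show that Galois conjugate classes grow, and in Section \ref{sec:closing} we use this to prove the closing lemma. Theorems \ref{thm:arcs} and \ref{thm:ratner} are proved in Section \ref{sec:equi}, and the results on the affine group in Section \ref{sec:affine}. Appendix \ref{app:count} derives Corollary \ref{cor:count}.

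The letters $C$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on $\M$, or in Section \ref{sec:lines} only on $k$ and $\gamma$. We often absorb constant factors into powers of a parameter that is at least $2$. The Lebesgue measure of a set $E$ is $|E|$.

\section{A projection theorem for families of lines}\label{sec:lines}

Let $k\ge1$ and $J:=[-2,2]$. We will use several times that, for a nonzero pair $v=(v_1,v_2)$ of vectors in a Euclidean space,
\begin{equation}\label{eq:linear}
\big|\{s\in J:\ |v_1+sv_2|\le\epsilon|v|\}\big|~\le~C\epsilon .
\end{equation}
A point $z=(z_1,z_2)\in\R^k\times\R^k$ determines the line $s\mapsto p(s,z):=(s,z_1+sz_2)$ in $\R^{k+1}$. For a linear functional $\chi$ on $\R^k$, write $\chi(z):=(\chi(z_1),\chi(z_2))\in\R^2$.

A family of lines of measure $M^{-2}$ can sweep out a set of measure about $M^{-1}$. This happens when $z_1$ and $z_2$ range over one small convex set. The next proposition shows that every such family concentrates in some coordinate $\chi$.

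\begin{prop}\label{prop:lines}
For each $\gamma\in(0,1]$ there exists $C_1\ge1$ with the following property. Let $K\ge2$ and $M\ge1$. Let $\sigma$ be a measure of mass at most $1$ on the unit ball of $\R^k\times\R^k$, and let $\E\subset J\times\R^k$ be measurable. Suppose that
\begin{enumerate}
\item $\sigma$ has density at most $KM^2$;
\item $|\E|\le K/M$;
\item $(ds\otimes\sigma)(p^{-1}\E)\ge1/K$;
\item $\sigma\{z:|\chi(z)-w|\le\epsilon\}\le K\epsilon^\gamma$ for all unit functionals $\chi$, all $w\in\R^2$, and all $\epsilon\ge K^{-C_1}$.
\end{enumerate}
Then $M\le K^{C_1}$.
\end{prop}

\begin{proof}
Let $n:=k+1$. We will find a large subset of $\E$ whose radial projections from $n$ points in general position are all small.

The measure $\bar\sigma:=p_*(ds|_J\otimes\sigma)$ is absolutely continuous and is supported in the ball of radius $5$ in $\R^n$. Let $\E'$ be the part of $\E$ where its density is at least $M/(2K^2)$. By (2) and (3), $\bar\sigma(\E')\ge1/(2K)$. Let $\lambda$ be $M$ times the Lebesgue measure on $\E'$. Then $\lambda$ has mass at most $K$, and $\lambda\le2K^2\bar\sigma$.

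We first show that $\lambda$ gives little mass to the $\rho$-neighborhood of a hyperplane, for $\rho\le1/16$. Write the hyperplane as $\{(s,w):\chi(w)+as+b=0\}$ with $|\chi|^2+a^2=1$, and put $e(z):=\chi(z)+(b,a)$. The distance from $p(s,z)$ to the hyperplane is $|e_1(z)+se_2(z)|$. By (\ref{eq:linear}), the points $z$ with $|e(z)|\ge\sqrt\rho$ contribute at most $C\sqrt\rho$ to the $\bar\sigma$-measure of the neighborhood. If some $z$ in the unit ball has $|e(z)|<\sqrt\rho$, then $|a|\le|\chi|+1/4$, and so $|\chi|\ge1/2$. Then (4), with $\epsilon=2\sqrt\rho$, bounds the measure of these $z$. Provided that $\rho\ge K^{-C_1}$, we conclude that
\begin{equation}\label{eq:hyperplane}
\lambda(\text{$\rho$-neighborhood of a hyperplane})~\le~CK^3\rho^{\gamma/2}.
\end{equation}

Call $z$, or its line, {\it rich} if $J_z:=\{s\in J:p(s,z)\in\E'\}$ has measure at least $1/(4K)$. The rich $z$ have $\sigma$-measure at least $1/(16K)$. By (1), they have Lebesgue measure at least $1/(16K^2M^2)$. Let $\Gamma$ be the set of pairs of distinct points of $\E'$ that lie on a common rich line. The map $(s,s',z)\mapsto(p(s,z),p(s',z))$ is injective where $s\ne s'$, and its Jacobian is $|s-s'|^k$. Therefore
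$$
(\lambda\otimes\lambda)(\Gamma)~=~M^2\int_{z\text{ rich}}\iint_{J_z\times J_z}|s-s'|^k\,ds\,ds'\,dz~\ge~cK^{-k-4}.
$$
By H\"older's inequality, the tuples $(p_1,\dots,p_n,q)$ with $(p_i,q)\in\Gamma$ for every $i$ have $\lambda^{n+1}$-measure at least $K^{-C}$.

Put $\rho:=K^{-C_2}$. If $C_2=C_2(k,\gamma)$ is large, then (\ref{eq:hyperplane}) shows that in at least half of these tuples each entry is at distance at least $\rho$ from the affine span of the preceding entries. We fix $C_2$ and require $C_1\ge C_2$. By Fubini's theorem we can fix $p_1,\dots,p_n$ and a compact set $\Omega$ of points $q$ completing such a tuple, with $|\Omega|\ge K^{-C}/M$.

Let $\Theta_i\subset S^k$ be the set of directions from $p_i$ to the points of $\Omega$. Each of them spans a rich line through $p_i$. The integral of $|y-p_i|^k$ over the points $y$ of $\E'$ on such a line is at least $cK^{-n}$. Polar coordinates at $p_i$ thus give
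$$
|\Theta_i|~\le~CK^n|\E'|~\le~K^C/M .
$$

Choose $q_0\in\Omega$, and let $b_0,\dots,b_n$ be the barycentric coordinates of the simplex $q_0,p_1,\dots,p_n$. This simplex has volume at least $\rho^n/n!$, so $|db_j|\le K^C$. On $\Omega$ we have $\rho/10\le|b_0|\le10/\rho$. Hence the projective map $\Psi:=(b_1/b_0,\dots,b_n/b_0)$ has Jacobian at least $K^{-C}$ on $\Omega$, and $|\Psi(\Omega)|\ge K^{-C}/M$.

If $q\in\Omega$ lies in direction $\theta$ from $p_i$ and $j\ne i$, then $b_j(q)/b_0(q)=db_j(\theta)/db_0(\theta)$. Moreover $|db_0(\theta)|\ge\rho/100$. So the projection of $\Psi(\Omega)$ that forgets the $i$-th coordinate is the image of $\Theta_i$ under a map whose derivative is at most $K^C$ on $\Theta_i$. This projection therefore has measure at most $K^C/M$.

The Loomis--Whitney inequality \cite{LW} bounds $|\Psi(\Omega)|^{n-1}$ by the product of the measures of these $n$ projections. Thus $(K^{-C}/M)^{n-1}\le(K^C/M)^n$, and $M\le K^{C_1}$ for a suitable $C_1\ge C_2$.
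\end{proof}

\section{Rank one manifolds and their obstruction vectors}\label{sec:geometry}

From now on $\M$ has rank one. In the nonarithmetic case, we temporarily define the vectors of type (ii) using an arbitrary finite collection $\cZ$ of proper affine invariant submanifolds $\N$. The constants in this section may depend on $\cZ$. We choose $\cZ$ in Section \ref{sec:growth} and identify it in Section \ref{sec:equi}.

Give $G$ the right-invariant metric $d$ determined by the Frobenius norm, and let $G(r)$ be the ball of radius $r$ about the identity. Define
$$
\Sa_tf(x)~=~\int f\,d\nu_{x,t}~:=~\frac12\int_{-1}^1f(a_tu_sx)\,ds .
$$
From $a_tu_{s'}a_Tu_s=a_{t+T}u_{s+e^{-2T}s'}$ we obtain, for $t,T\ge0$,
\begin{equation}\label{eq:markov}
\Sa_{T+t}f\le2\,\Sa_T\Sa_tf\quad\text{if }f\ge0,\qquad\qquad|\Sa_{T+t}f-\Sa_T\Sa_tf|\le Ce^{-2T}\sup|f| .
\end{equation}
Let $r$ be small, $h\in G(r)$, $|s|\le1$ and $t\ge0$. Factor $u_sh$ as a lower triangular matrix times $u_{s'}$. Conjugation by $a_t$ does not expand lower triangular matrices, so
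\begin{equation}\label{eq:commute}
a_tu_sh~\in~G(Cr)\,a_tu_{s'},\qquad\text{where $s\mapsto s'$ is $Cr$-close to the identity in $C^1$.}
\end{equation}
In the same way,
\begin{equation}\label{eq:circle}
a_tr_\theta~\in~G(C|\theta|)\,a_tu_{\tan\theta}\qquad\text{for }|\theta|\le\pi/4 .
\end{equation}

Let $\sys(x)$ be the length of a shortest saddle connection, and put $H:=\max(2,1/\sys)$. This function is proper on $\M$. We recall three known results. They remain valid with marked points and on finite covers; see \cite[Appendix B]{JS} and \cite[Remark 2.4]{AG}.

\begin{itemize}
\item {\it Recurrence} \cite{EMa,Ath}, \cite[\S6]{AG}. For $t\ge0$,
\begin{equation}\label{eq:rec}
\Sa_t(H^{9/8})~\le~Ce^{-ct}H^{9/8}+C .
\end{equation}
\item {\it Nondivergence} \cite[Theorem 6.3]{MW}. Let $I$ be an interval and $0<\rho\le1$. If each saddle connection of $x$ has length at least $\rho$ on $u_sx$ for some $s\in I$, then
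\begin{equation}\label{eq:MW}
|\{s\in I:\sys(u_sx)<\epsilon\}|~\le~C(\epsilon/\rho)^c\,|I| .
\end{equation}
\item {\it Spectral gap} \cite{AG}, combined with \cite{Rat}. If $\int f\,dm=0$, then
\begin{equation}\label{eq:mix}
\Big|\int f(gy)f(y)\,dm(y)\Big|~\le~C\|g\|^{-c}\,\|f\|_\Lip^2 .
\end{equation}
\end{itemize}

Next we describe the arithmetic structure. The field $\mathbf F$ is totally real \cite{Fi1}. Each embedding $\iota:\mathbf F\to\R$ gives a Galois conjugate flat bundle $\T^\iota\subset H^1(X,\Sigma;\R)$. Put
$$
L~:=~\bigoplus_\iota(\T^\iota)^*,
$$
an abstract direct sum. Let $\mathcal O$ be the ring of integers of $\mathbf F$, and let $\Lambda\subset L$ be the image of $H_1(X,\Sigma;\mathcal O)$ under the map $\beta\mapsto(\iota(\beta)|_{\T^\iota})_\iota$. By restriction of scalars, $\Lambda$ is a flat bundle of lattices in $L$. The group $G$ acts on these bundles by parallel transport.

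A vector $\xi\in L_x$ has components $\xi^\iota$. Because the rank is one, the component $\xi^{\rm id}$ is determined by
$$
\partial\xi:=\xi^{\rm id}|_\rr\in\rr^*\qquad\text{and}\qquad\hol_x\xi:=\big(\xi^{\rm id}(\Re\omega),\,\xi^{\rm id}(\Im\omega)\big)\in\R^2,
$$
and these two may be prescribed freely. Parallel transport preserves $\partial\xi$, and
\begin{equation}\label{eq:hol}
\hol_{g(x+z)}\,\xi~=~g\big(\hol_x\xi+(\partial\xi)(z)\big).
\end{equation}

On $H^1(X,\Sigma;\R)$ we use the continuous norm $\|\psi\|_x:=\sup_\beta|\psi(\beta)|/|\int_\beta\omega|$ of \cite{AGY}, where $\beta$ runs over the saddle connections. It gives dual norms on $H_1(X,\Sigma;\R)$, and on $(\T^\iota)^*$ for $\iota\ne{\rm id}$. Set
$$
\|\xi\|^+:=\max\Big(|\hol\,\xi|,\ \max_{\iota\ne{\rm id}}\|\xi^\iota\|\Big),\qquad\|\xi\|:=\max\big(|\partial\xi|,\|\xi\|^+\big).
$$
Transport by $g$ distorts each of these by a factor of at most $\|g\|$.

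\begin{lem}\label{lem:charts}
There exists $C_0\ge2$ such that the following hold for every $x\in\M$, with $r(x):=H(x)^{-C_0}$.
\begin{enumerate}[(a)]
\item The map $(h,z)\mapsto h(x+z)$ is defined and injective for $h\in G(100r(x))$ and $|z|\le100r(x)$.
\item Over its image, $\Lambda$ has a flat basis whose Euclidean coordinate norm agrees with $\|\cdot\|$ up to a factor $H(x)^{C_0}$. The same holds for $H_1(X,\Sigma;\Z)$.
\item At most $C_0R^k$ vectors in $\V_R(x)$ of type (ii) or (iii) have length at most $r(x)$.
\item If $0\ne\xi\in\Lambda_x$ and $|\partial\xi|\le R$, then $\|\xi\|^+\ge\min(\ell_R(x),\,r(x)/R)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:rec}) there exists $g$ with $\|g\|\le H(x)^C$ such that $gx$ lies in a fixed compact set. All the objects are equivariant, and $g$ distorts them by at most a power of $\|g\|$. So it suffices to prove the statements on a compact set, with constants in place of the powers of $H(x)$. There (a) and (b) are clear.

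Each $\N\in\cZ$ has boundedly many local branches near a point of the compact set. In the coordinates $(h,z)$, a branch is given by the condition that $z$ lie in a translate of $\R^2\otimes\rr_\N$. It therefore contributes at most one short vector of type (ii). In the arithmetic case, $\partial\Lambda$ is a fixed lattice in $\rr^*$, and it has $O(R^k)$ points of norm at most $R$. By (b), distinct elements of $\Lambda$ with the same image under $\partial$ have holonomies a definite distance apart. This proves (c).

In the arithmetic case, (d) holds because $\hol\,\xi\in\V_R(x)$. In the nonarithmetic case, evaluate $\xi^{\rm id}$ on a local flat basis of $\T$ with coordinates in $\mathcal O$. One of the values is a nonzero algebraic integer, so the product of its conjugates has absolute value at least $1$. Hence $\|\xi\|\cdot(\|\xi\|^+)^{[\mathbf F:\Q]-1}\ge c$. If $\|\xi\|^+\le1$, this gives $\|\xi\|^+\ge c/R$.
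\end{proof}

For $r\le r(x)$ define the {\it chart} $U(x,r):=\{h(x+z):h\in G(r),\ |z|\le r\}$. The changes of coordinates between charts are right translations in the unimodular group $G\ltimes V$. Thus $m$ equals the same constant multiple of $dh\,dz$ in every chart. Since $m$ is finite, a packing argument shows that $\{H\le K\}$ is covered by $K^C$ charts $U(x,K^{-C_0})$ with $H(x)\le K$.

Let $F_R(x)$ be the supremum of $1$ and the numbers $|v|^{-1/C_0}$, where $v\in\V_R(x)$ has type (ii) or (iii). Put $W_R:=F_R+H^{9/8}$, so that $\ell_R^{-1/C_0}\le W_R\le C\ell_R^{-2}$. The next lemma says that $W_R$ is a Margulis function, of the kind used in \cite{EMM}.

\begin{lem}\label{lem:avoid}
We have $\Sa_TW_R\le R^C(e^{-cT}W_R+1)$ for $T\ge0$. In particular, there exists $A_0\ge1$ such that if
\begin{equation}\label{eq:ripe}
T~\ge~A_0\log\big(R/\ell_R(x)\big),
\end{equation}
then $\int H\,d\nu_{x,T}\le C$ and $\nu_{x,T}\{\ell_R<R^{-A_0}\}\le1/R$.
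\end{lem}

\begin{proof}
Let $\eta:=1/C_0\le1/2$. By (\ref{eq:linear}), $\int_{-1}^1|a_tu_sv|^{-\eta}ds\le Ce^{-\eta t}|v|^{-\eta}$. We apply this to the vectors counted in Lemma \ref{lem:charts}(c). Every other vector satisfies $|a_tu_sv|\ge e^{-t}r(x)/2$. Hence
$$
\Sa_tF_R~\le~CR^ke^{-\eta t}F_R+Ce^{\eta t}H .
$$
Let $\tau$ be a large constant multiple of $\log R$, and put $W:=F_R+e^\tau H^{9/8}$. Together with (\ref{eq:rec}), the last inequality gives $2\,\Sa_\tau W\le e^{-c\tau}W+Ce^\tau$. Also $\Sa_tW\le R^CW$ for $0\le t\le\tau$. Iterating by means of (\ref{eq:markov}) proves the first claim. The others follow from (\ref{eq:rec}) and Markov's inequality.
\end{proof}

We call the pair $(x,T)$ {\it $R$-ripe} if (\ref{eq:ripe}) holds. The function $\ell_R$ is nonincreasing in $R$. Therefore, if $(x,T)$ is $R$-ripe, $t\ge0$ and $2\le R'\le e^{-t}R$, then $(x,T-t)$ is $R'$-ripe.

\section{Growth of Galois conjugates}\label{sec:growth}

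In this section we choose $\cZ$ and show that $\|\cdot\|^+$ grows along most of an expanding arc. The method combines those of Furstenberg and Kifer \cite{FK} and of Chaika and Eskin \cite{CE}.

\begin{prop}\label{prop:growth}
One can choose $\cZ$ and $\lambda>0$ so that for all $x\in\M$, $\xi\in L_x$ and $t\ge0$,
$$
\big|\{s\in[-1,1]:\ \|a_tu_s\xi\|^+<e^{\lambda t}\|\xi\|^+\}\big|~\le~C\,\ell_2(x)^{-2}\,e^{-ct}.
$$
\end{prop}

Let $\mu$ be the normalized Haar measure on $\{\|g\|\le2\}$, and let $\Pa f(x):=\int f(gx)\,d\mu(g)$. Let $g_n=h_n\cdots h_1$ be the random walk with independent steps of law $\mu$. We use the following results, in which $\iota\ne{\rm id}$.

\begin{itemize}
\item The algebraic hull of the $G$-action on $\T^\iota$ is the group of all automorphisms that act trivially on the kernel of the projection to $H^1(X;\R)$ and symplectically on its image \cite[Theorem 1.2]{EFW}.
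\item On this two-dimensional image, the top Lyapunov exponent is positive \cite{Fi2}. Let $\lambda_\iota\in(0,1)$ be the corresponding exponent of the random walk.
\item Given $f\in C_c(\M)$ and $\epsilon>0$, there are finitely many proper affine invariant submanifolds such that, on each compact set disjoint from them, $|\frac1N\sum_{j<N}\Pa^jf-\int f\,dm|<\epsilon$ for all large $N$ \cite[Theorem 2.9]{EMM}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
It suffices to treat each term in the definition of $\|\cdot\|^+$. For $\hol\,\xi$ the estimate follows from (\ref{eq:linear}). So fix $\iota\ne{\rm id}$ and let $\xi\in(\T^\iota)^*$ be nonzero. On the projectivization of this bundle, consider the bounded continuous function
$$
\psi([\xi])~:=~\int\log\frac{\|g\xi\|}{\|\xi\|}\,d\mu(g).
$$

We first claim that $\int\psi\,d\hat m\ge\lambda_\iota$ for every $\mu$-stationary probability measure $\hat m$ that projects to $m$. We may assume that $\hat m$ is ergodic. Its conditional measures satisfy $\hat m_y=\int g_*\hat m_{g^{-1}y}\,d\mu(g)$. Hence the spans $E_y$ of their supports satisfy $gE_y\subset E_{gy}$ almost surely. Since $m$ is invariant, equality holds, and $E$ is a $G$-invariant subbundle.

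Thus $E$ is preserved by the algebraic hull. By the description of the hull, each nonzero invariant subspace of $(\T^\iota)^*$ contains the plane of functionals that factor through $H^1(X;\R)$. So the top exponent on $E$ is at least $\lambda_\iota$. On the other hand, Birkhoff's theorem shows that $E_y$ is spanned by vectors that almost surely grow at the rate $\int\psi\,d\hat m$. The claim follows.

Consider a sequence of Ces\`aro averages of the walk on the projective bundle, with arbitrary starting points and with lengths tending to infinity. If their projections converge to $m$, then the sequence is tight, and each limit is a stationary measure over $m$. Therefore there is a weak-$*$ neighborhood of $m$ such that each sufficiently long Ces\`aro average whose projection lies in it gives $\psi$ an integral of at least $\lambda_\iota/2$.

We apply the theorem of \cite{EMM} to the finitely many functions that define this neighborhood, and we do so for every $\iota$. Let $\cZ$ consist of the maximal members of the resulting finite collection. For each compact set $\mathcal K$ disjoint from $\bigcup\cZ$ and all large $N$, we obtain
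\begin{equation}\label{eq:drift}
\mathbb E\,\log\frac{\|g_N\xi\|}{\|\xi\|}~\ge~\frac{\lambda_\iota N}2\qquad\text{for all nonzero $\xi$ over $\mathcal K$.}
\end{equation}

Let $W:=W_2$. The sublevel sets of $W$ are relatively compact in $\M\setminus\bigcup\cZ$. This function is rotation invariant, so Lemma \ref{lem:avoid} and (\ref{eq:circle}) give
$$
\Pa^NW~\le~C\,\mathbb E\big(\|g_N\|^{-c}\big)\,W+b,
$$
with $b$ independent of $N$. The coefficient of $W$ tends to $0$ as $N\to\infty$. Put $\epsilon:=\lambda_\iota/10$, and choose $\theta>0$ with $(1+b)(2\theta)^\epsilon\le e^{-1}$. Let $\mathcal K$ be the closure of $\{W\le b/\theta\}$. Fix $N$ so that (\ref{eq:drift}) holds and $\Pa^NW\le\theta W+b$.

Then $\Pa^NW\le2\theta W$ off $\mathcal K$, and $\Pa^NW\le(1+b)W$ everywhere. If we divide $W(g_{jN}x)$ by the product of the factors that apply at the earlier times $0,N,\dots,(j-1)N$, we obtain a supermartingale. So the probability that the walk is outside $\mathcal K$ at more than $\epsilon j$ of these times is at most $W(x)e^{-j}$.

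The increments of $\log\|g_{jN}\xi\|$ are bounded by $N$. By (\ref{eq:drift}), an increment has conditional mean at least $\lambda_\iota N/2$ when it starts over $\mathcal K$. Azuma's inequality now yields
\begin{equation}\label{eq:LD}
\mathbb P\big(\|g_n\xi\|\le e^{\lambda_\iota n/4}\|\xi\|\big)~\le~C\,W(x)\,e^{-cn}.
\end{equation}

Finally, stop the walk at the first time $n$ with $\|g_n\|\ge e^t$. Then $n\ge t$, and $g_n=r_{\vartheta'}a_{t'}r_\vartheta$ with $t\le t'\le t+1$. Since $\mu$ is rotation invariant, $\vartheta$ is uniformly distributed modulo $\pi$. If $s=\tan\vartheta$ lies in $[-1,1]$, then $\|g_n\xi\|\le C\|a_tu_s\xi\|$ by (\ref{eq:circle}). Summing (\ref{eq:LD}) over $n\ge t$ proves the estimate for each $\lambda\le\lambda_\iota/8$.
\end{proof}

\section{A closing lemma}\label{sec:closing}

We now verify hypothesis (4) of Proposition \ref{prop:lines} for expanded arcs.

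\begin{prop}\label{prop:closing}
There exists $\gamma\in(0,1]$ such that the following holds for all sufficiently small $\epsilon$. Let $(x,T)$ be $\epsilon^{-1}$-ripe, and let $U=U(y_0,r)$ be a chart with $H(y_0)\le\epsilon^{-\gamma}$. Then for each unit $\chi\in\rr^*$ and each $w\in\R^2$, the set
$$
S~:=~\{h(y_0+z)\in U:\ |\chi(z)-w|\le\epsilon\}
$$
satisfies $\nu_{x,T}(S)\le\epsilon^\gamma$.
\end{prop}

\begin{proof}
Let $\zeta$ be the flat section of $\T^*\subset L$ over $U$ with $\partial\zeta=\chi$ and $\hol_{y_0}\zeta=-w$. By (\ref{eq:hol}), $|\hol\,\zeta|\le2\epsilon$ on $S$. Using Lemma \ref{lem:charts}(b), identify $(L,\Lambda)$ over $U$ with $(\R^n,\Z^n)$. The Euclidean norm $|\cdot|$ agrees with $\|\cdot\|$ up to the factor $D:=H(y_0)^{C_0}$. In particular $|\zeta|\ge1/D$.

We first attach an integral vector to $\zeta$. Let $B\ge3$ be a constant, to be chosen in terms of $\M$ alone. Define $Q_0<\dots<Q_n$ by $Q_n=\epsilon^{-1/(4n)}$ and $Q_{j+1}=Q_j^B$. We take $\gamma$ so small that $\epsilon^{-\gamma C_0}\le Q_0^{1/4}$. Then $D\le Q_0^{1/4}$.

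Let $E(Q)\subset\R^n$ be the common kernel of all integral covectors $\varphi$ with
$$
|\varphi|\le Q\qquad\text{and}\qquad|\varphi(\zeta)|\le\sqrt\epsilon\,|\zeta| .
$$
If $n$ of these covectors were independent, Cramer's rule would give $|\zeta|\le CQ^{n-1}\sqrt\epsilon\,|\zeta|$. This is false for $Q\le Q_n$. So $E(Q_0)\supset\dots\supset E(Q_n)$ is a chain of $n+1$ nonzero subspaces, and $E(Q)=E(Q^B)$ for some $Q=Q_j$ with $j<n$. By Cramer's rule again, $E(Q)$ contains a nonzero integral vector $\xi'$ with $|\xi'|\le CQ^{n-1}$. Put
$$
R:=Q^n,\qquad e^t:=Q^{B/3}.
$$
Then $\|\xi'\|\le R$ throughout $U$. Since $e^tR\le\epsilon^{-1}$, the pair $(x,T-t)$ is $R$-ripe.

Fix $y\in\M$ with $\ell_R(y)\ge R^{-A_0}$, and let $I:=\{s\in[-1,1]:a_tu_sy\in S\}$. We claim that $|I|\le1/R$. We may assume that $I$ is not empty.

For $s\in I$, let $P_s:L_y\to\R^n$ be the transport by $a_tu_s$. It maps $\Lambda_y$ onto $\Z^n$. Let $\zeta_y\in\T_y^*$ be the vector with $\partial\zeta_y=\chi$ and $\hol_y\zeta_y=0$. These two conditions are $G$-invariant, so $|P_s\zeta_y-\zeta|\le2D\epsilon$. For $s,s'\in I$, the integral matrix $N:=P_sP_{s'}^{-1}-\mathrm{Id}$ satisfies $\|N\|\le5D^2e^{2t}\le Q^B$. Furthermore
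$$
N\zeta~=~P_sP_{s'}^{-1}(\zeta-P_{s'}\zeta_y)+(P_s\zeta_y-\zeta),
$$
and so $|N\zeta|\le6Q_nD\epsilon\le\sqrt\epsilon\,|\zeta|$.

The rows of $N$ are therefore among the covectors that define $E(Q^B)$, and $N\xi'=0$. In other words, the nonzero vector $\xi:=P_s^{-1}\xi'\in\Lambda_y$ does not depend on $s\in I$.

We have $|\partial\xi|=|\partial\xi'|\le R$. Lemma \ref{lem:charts}(d) gives $\|\xi\|^+\ge R^{-C}$, where $C$ does not depend on $B$. On the other hand, $\|a_tu_s\xi\|^+\le R$ for each $s\in I$. Recall that $e^t=R^{B/(3n)}$. If $B$ is large, then $I$ lies in the exceptional set of Proposition \ref{prop:growth}, and $|I|\le CR^{2A_0}e^{-ct}\le1/R$. This proves the claim.

By (\ref{eq:markov}), the claim, and Lemma \ref{lem:avoid},
$$
\nu_{x,T}(S)~\le~2\int\Sa_t\one_S\,d\nu_{x,T-t}~\le~4/R~\le~\epsilon^\gamma. \qedhere
$$
\end{proof}

\section{Equidistribution of arcs and of horocycle orbits}\label{sec:equi}

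In this section we combine Propositions \ref{prop:lines} and \ref{prop:closing} with the spectral gap. For a Borel set $E\subset\M$, define the thickening
$$
E^\delta~:=~\{g(y+v):\ y\in E,\ g\in G(1),\ |v|\le\delta,\ y+v\text{ is defined}\}.
$$
For $\beta>0$ consider the following statement. Informally, it says that expanded arcs have transverse dimension at least $2k-\beta$.

\begin{quote}
$\mathbf D(\beta)$: There exists $A\ge1$ such that if $0<\delta<1/A$, the pair $(x,T)$ is $\delta^{-A}$-ripe, and $m(E^\delta)\le\delta^\beta$, then $\nu_{x,T}(E)\le\delta^{1/A}$.
\end{quote}

\begin{prop}\label{prop:dimension}
The statement $\mathbf D(\beta)$ holds for every $\beta>0$.
\end{prop}

\begin{proof}
If $E$ contains a point $y$ with $r(y)\ge\delta$, then $m(E^\delta)\ge c\,r(y)^3\delta^{2k}$. So if $\beta>2k$ and $m(E^\delta)\le\delta^\beta$, then $E\subset\{H>\delta^{-c'}\}$ for some $c'=c'(\beta)>0$. Thus Lemma \ref{lem:avoid} gives $\mathbf D(\beta)$ for $\beta>2k$.

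Now let $k\ge1$, and suppose that $\mathbf D(\beta)$ holds with the constant $A$ for some $\beta\le2k+1$. Take $\gamma$ from Proposition \ref{prop:closing} and $C_1$ from Proposition \ref{prop:lines}, and put
$$
\eta~:=~\frac{\beta}{(2k+2)\,C_1}.
$$
We will prove $\mathbf D(\beta-\eta/2)$. The ratio $\eta/\beta$ is constant, so iteration then proves the proposition.

Let $A'$ be large in terms of $A$ and $\eta$, and let $\delta$ be small in terms of $A'$. Set
$$
M:=\delta^{-\beta},\qquad K:=\delta^{-\eta},\qquad K_0:=\delta^{-1/A'},\qquad e^t:=\delta^{-1},\qquad\delta_1:=\delta^2/100 .
$$
Suppose, for a contradiction, that $(x,T)$ is $\delta^{-A'}$-ripe, that $m(E^\delta)\le K^{1/2}/M$, and that $\nu_{x,T}(E)>1/K_0$.

Put $\nu:=\nu_{x,T-t}$. By (\ref{eq:markov}) we have $\int\Sa_t\one_E\,d\nu\ge1/(2K_0)$, while $\nu\{H>K_0^2\}\le CK_0^{-2}$. Hence there is a chart $U=U(y_0,r)$, with $H(y_0)\le K_0^2$ and $r=K_0^{-2C_0}$, such that $\int_U\Sa_t\one_E\,d\nu\ge K_0^{-C}$. Let $\sigma_0$ be the image of $\nu|_U$ under the coordinate $z$, and let
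$$
\mathcal B~:=~\{(s,z):\ s\in J,\ |z|\le r,\ a_tu_s(y_0+z)\in G(1/4)\,E\}.
$$
By (\ref{eq:commute}),
\begin{equation}\label{eq:B}
(ds\otimes\sigma_0)(\mathcal B)~\ge~K_0^{-C}.
\end{equation}

Tile $V$ by cubes of diameter $\delta_1$. Call a cube $Q$ {\it heavy} if $\sigma_0(Q)>KM^2|Q|$. Let $\sigma$ be obtained from $\sigma_0$ by deleting the heavy cubes and spreading the mass of each remaining cube uniformly over it. Let
$$
\E~:=~\{(s,w)\in J\times\rr:\ |w-z_1-sz_2|\le3\delta_1\text{ for some $z$ with }(s,z)\in\mathcal B\}.
$$
We check the hypotheses of Proposition \ref{prop:lines}. Hypothesis (1) holds by construction.

{\it Hypothesis (2).} Let $(s,w)\in\E$, with $z$ as in the definition. For $|z_2'|\le r$ put $z':=(w-sz_2',\,z_2')$. Then $|z'|\le10r$, and
$$
a_tu_s(z'-z)~=~\big(\delta^{-1}(w-z_1-sz_2),\ \delta(z_2'-z_2)\big)
$$
has length at most $\delta/10$. Therefore $a_tu_s(y_0+z')=g(y+v)$ with $g\in G(1/4)$, $y\in E$ and $|v|\le\delta$. It follows that
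$$
b\,u_s(y_0+z')~\in~a_{-t}E^\delta
$$
for each lower triangular $b\in G(r)$.

The pairs $(bu_s,z')$ obtained in this way form a subset of $G\times V$ of measure at least $c\,r^{k+2}|\E|$. Their first coordinates lie in a fixed compact set, which is covered by $Cr^{-3}$ left translates of $G(r)$. By Lemma \ref{lem:charts}(a), the map $(h,z')\mapsto h(y_0+z')$ is at most $Cr^{-3}$-to-one on this subset. Since $a_t$ preserves $m$, we get $|\E|\le K_0^C\,m(E^\delta)\le K/M$.

{\it Hypothesis (3).} The heavy cubes have total volume at most $1/(KM^2)$. So the set $E_1$ of points of $U$ that lie over heavy cubes satisfies $m(E_1^{\delta_1})\le C/(KM^2)\le\delta_1^\beta$. The pair $(x,T-t)$ is $\delta_1^{-A}$-ripe, and $\mathbf D(\beta)$ gives $\nu(E_1)\le\delta_1^{1/A}$. This is much smaller than the right side of (\ref{eq:B}). If $(s,z)\in\mathcal B$ and $z'$ lies in the same cube as $z$, then $p(s,z')\in\E$. Hence $(ds\otimes\sigma)(p^{-1}\E)\ge K_0^{-C}\ge1/K$.

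{\it Hypothesis (4).} There is nothing to prove if $\epsilon\ge1/K$. Let $K^{-C_1}\le\epsilon\le1/K$. By the choice of $\eta$ we have $\epsilon\ge\delta$. So each cube that meets $\{|\chi(z)-w|\le\epsilon\}$ lies in $\{|\chi(z)-w|\le2\epsilon\}$. Also $H(y_0)\le K_0^2\le(2\epsilon)^{-\gamma}$. Proposition \ref{prop:closing} bounds the mass of these cubes by $(2\epsilon)^\gamma\le K\epsilon^\gamma$.

Proposition \ref{prop:lines} now gives $M\le K^{C_1}=M^{1/(2k+2)}$, a contradiction. Enlarging $A'$ to account for the smallness of $\delta$, we obtain $\mathbf D(\beta-\eta/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arcs}]
We may assume that $\int f\,dm=0$, that $\|f\|_\Lip=1$, and that $R$ is large. For large $\tau$ put $F:=\Sa_\tau f$. By (\ref{eq:mix}) there exists $c_1\in(0,1)$ such that
$$
\int F^2\,dm~\le~C\int_{-1}^1\int_{-1}^1\|u_{e^{2\tau}(s-s')}\|^{-c}\,ds\,ds'~\le~Ce^{-2c_1\tau}.
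$$
We have $|F(y+v)-F(y)|\le2e^\tau|v|$. By (\ref{eq:commute}) we also have $|F(hy)-F(y)|\le C\,d(h,1)$.

Put $\theta:=e^{-c_1\tau/5}$, $\delta:=e^{-2\tau}$ and $E:=\{|F|>\theta\}$. The ball $G(1)$ is covered by $C\theta^{-3}$ left translates of $G(c\theta)$. So $E^\delta$ is covered by $C\theta^{-3}$ translates of $\{|F|>\theta/2\}$, and Chebyshev's inequality gives
$$
m(E^\delta)~\le~C\theta^{-5}e^{-2c_1\tau}~\le~\delta^{c_1/4}.
$$
Let $A_1$ be the constant in $\mathbf D(c_1/4)$, and choose $\tau$ so that $\delta=R^{-1/(2A_1)}$. If $(x,t)$ is $R$-ripe, then $(x,t-\tau)$ is $\delta^{-A_1}$-ripe. By (\ref{eq:markov}),
$$
|\Sa_tf(x)|~\le~\int|F|\,d\nu_{x,t-\tau}+Ce^{-2(t-\tau)}~\le~\theta+\delta^{1/A_1}+C/R~\le~CR^{-c}.
$$
This is the assertion for arcs.

For circles, let $e^{2\tau'}=R$. The circle average does not change if we replace $r_\theta$ by $r_{\arctan(s/R)}\,r_\theta$ and average over $s\in[-1,1]$. By (\ref{eq:circle}) and the identity $a_tu_{s/R}=a_{t-\tau'}u_sa_{\tau'}$, it equals
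$$
\frac1{2\pi}\int_0^{2\pi}\Sa_{t-\tau'}f(a_{\tau'}r_\theta x)\,d\theta~+~O(1/R).
$$
Since $\ell_R(a_{\tau'}r_\theta x)\ge\ell_R(x)/R$, the assertion for arcs applies to the integrand once $A$ is large.

It remains to identify $\cZ$ in the nonarithmetic case. If $x\notin\bigcup\cZ$, then $\ell_R(x)$ is positive and independent of $R$. By what we have proved, the orbit of $x$ is dense. So each proper affine invariant submanifold lies in $\bigcup\cZ$, and by ergodicity it lies in a single member of $\cZ$. Thus $\cZ$ is exactly the collection of maximal proper affine invariant submanifolds, as in the introduction.
\end{proof}

To pass from arcs to orbits we extend (\ref{eq:MW}) to all obstruction vectors. This is a form of the linearization method of Dani and Margulis \cite{DM}.

\begin{lem}\label{lem:nondiv}
There exists $B$ with the following property. Let $I$ be a compact interval, and suppose that $\max_{s\in I}|u_sv|\ge1$ for every $v\in\V_R(x)$. Then
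$$
|\{s\in I:\ \ell_R(u_sx)<R^{-B}\}|~\le~CR^{-c}\,|I| .
$$
\end{lem}

\begin{proof}
By (\ref{eq:MW}), the times with $H(u_sx)>R$ have measure at most $CR^{-c}|I|$. The same inequality provides $C_3$ such that, if an interval contains a time with $H(u_sx)\le R$, then $H(u_sx)\le C_3R$ on at least half of that interval. Put $r:=(C_3R)^{-C_0}$ and $\epsilon:=rR^{-k-1}$.

Let $\V'$ be the set of vectors $v$ of type (ii) or (iii) for which some $s\in I$ satisfies both $|u_sv|<\epsilon$ and $H(u_sx)\le R$. For $v\in\V'$, consider the interval $I_v:=\{s\in I:|u_sv|\le r\}$. The map $s\mapsto u_sv$ is affine, and its norm takes the value $r$ on $I_v$. Hence
$$
|\{s\in I:\ |u_sv|<\epsilon\}|~\le~4(\epsilon/r)\,|I_v| .
$$
On at least half of $I_v$ we have $H(u_sx)\le C_3R$. By Lemma \ref{lem:charts}(c), such a time lies in at most $C_0R^k$ of the intervals $I_v$. Therefore $\sum_{v\in\V'}|I_v|\le2C_0R^k|I|$.

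It follows that the times with $H(u_sx)\le R$ and $\ell_R(u_sx)<\epsilon$ have measure at most $C|I|/R$. Finally, $\epsilon\ge R^{-B}$ for a constant $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratner}]
Let $A_2$ be the constant of Theorem \ref{thm:arcs}, and put
$$
\tau:=A_2(B+1)\log R,\qquad x':=a_{-\tau}x,\qquad T':=e^{-2\tau}T .
$$
If $A$ is large, then $T'\ge R$ and $2e^\tau\le R^A$.

Suppose that some $v\in\V_R(x)$ satisfies $|u_sa_{-\tau}v|<1$ for all $s\in[0,T']$. Taking $s=0$ and $s=T'$ gives $|v_1|<e^\tau$ and $|v_1+Tv_2|<e^\tau$. Thus alternative (2) holds.

Otherwise Lemma \ref{lem:nondiv} applies to $x'$ and $[0,T']$. We have
$$
\frac1T\int_0^Tf(u_sx)\,ds~=~\frac1{T'}\int_0^{T'}f(a_\tau u_sx')\,ds~=~\frac1{T'}\int_0^{T'}\Sa_\tau f(u_sx')\,ds+O\Big(\frac{\sup|f|}{R}\Big).
$$
Outside a proportion $CR^{-c}$ of the times $s$, we have $\ell_R(u_sx')\ge R^{-B}$, so that Theorem \ref{thm:arcs} applies to $\Sa_\tau f(u_sx')$. This gives alternative (1).
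\end{proof}

\section{Affine orbits and Diophantine approximation}\label{sec:affine}

We return to a nonarithmetic lattice surface $(X,\omega)$. Let $X^{(k)}\subset X^k$ be the set of tuples of distinct regular points, and put
$$
Y~:=~(G\times X^{(k)})/\Aff^+_\omega,\qquad(g,\mathbf y)\cdot\phi:=(g\,D\phi,\ \phi^{-1}(\mathbf y)).
$$
The class $[g,\mathbf y]$ represents the surface $g\omega$ marked at $\mathbf y$. This identifies $Y$ with the affine invariant manifold of all $k$-fold markings of surfaces in the closed orbit of $\omega$. See \cite[\S5]{JS} for $k=1$ and \cite{AW} in general. This manifold has rank one, and $V$ acts on it by moving the marked points. Its field of definition is the trace field, so it is nonarithmetic. We lift points and functions from $Y$ to a component of the finite cover used above.

\begin{proof}[Proof of Theorem \ref{thm:affine}]
If $\mathbf x$ has dense orbit, then $\mathbf x\in X^{(k)}$, and $[1,\mathbf x]$ lies in no proper affine invariant submanifold. So $\ell:=\ell_R([1,\mathbf x])$ is positive, and it does not depend on $R$. If $k=1$, then the proper submanifolds are closed orbits, and these come from marking a point of $\Per$. The zeros of $\omega$ also lie in $\Per$. So in this case $\ell\ge c\,d_\omega(x,\Per)$ for every $x\notin\Per$.

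Apply Theorem \ref{thm:arcs} with $R=\ell e^{t/A}$, and put $\kappa_0:=1/A^2$. The circle averages about $[1,\mathbf x]$ then have error at most $C\ell^{-1}e^{-\kappa_0t}$ times the Lipschitz norm. (This bound is trivial when $R<2$.) Let $G_T:=\{\|g\|\le T\}$, whose Haar volume is a constant multiple of $(T-T^{-1})^2$. Integrating in polar coordinates gives
\begin{equation}\label{eq:ball}
\frac1{{\rm vol}(G_T)}\int_{G_T}F([g,\mathbf x])\,dg~=~\int F\,dm+O\big(\ell^{-1}T^{-\kappa_0}\|F\|_\Lip\big).
\end{equation}

We may assume that $f\ge0$. For small $\epsilon$, let $\psi\ge0$ be supported in $G(\epsilon)$, with integral $1$ and $\|\psi\|_\Lip\le C\epsilon^{-4}$. Define
$$
F([g,\mathbf y])~:=~\sum_{\phi\in\Aff^+_\omega}\psi(g\,D\phi^{-1})\,f(\phi(\mathbf y)).
$$
Boundedly many terms are nonzero at each point, so $\|F\|_\Lip\le C\epsilon^{-4}\|f\|_\Lip$. By unfolding, $\int F\,dm=c_0\int f\,d\mu_\omega^k$, where $c_0>0$ depends only on $\omega$. Moreover
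$$
\int_{G_{Te^{-\epsilon}}}F([g,\mathbf x])\,dg~\le~\sum_{\phi\in\Aff_T}f(\phi(\mathbf x))~\le~\int_{G_{Te^{\epsilon}}}F([g,\mathbf x])\,dg .
$$
Take $\kappa:=\kappa_0/5$ and $\epsilon:=T^{-\kappa}$. For large $T$, (\ref{eq:ball}) yields
$$
\sum_{\phi\in\Aff_T}f(\phi(\mathbf x))~=~c_0\,{\rm vol}(G_T)\Big(\int f\,d\mu_\omega^k+O\big(\ell^{-1}T^{-\kappa}\|f\|_\Lip\big)\Big).
$$
With $f=1$ and one fixed tuple, this gives $|\Aff_T|=c_0\,{\rm vol}(G_T)(1+O(T^{-\kappa}))$. Dividing the two formulas proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dio}]
We may assume that $\kappa\le1$. Put $\alpha:=\kappa/(4k+2)$ and
$$
f(\mathbf z)~:=~\max\Big(0,\ 1-T^\alpha\max_id_\omega(z_i,y_i)\Big).
$$
Then $\int f\,d\mu_\omega^k\ge cT^{-2k\alpha}$ and $\|f\|_\Lip\le2T^\alpha$, uniformly in $\mathbf y$. For $T\ge T_0(\mathbf x)$, Theorem \ref{thm:affine} shows that $f(\phi(\mathbf x))>0$ for at least $cT^{2-2k\alpha}\ge T$ elements $\phi\in\Aff_T$.
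\end{proof}

\appendix

\section{Counting with a power saving}\label{app:count}

We prove Corollary \ref{cor:count} by keeping track of the errors in the argument of Eskin and Masur \cite{EMa}. Compare \cite{NRW}. Here $\M$ is the orbit closure of $x$, and constants may depend on $x$.

We first note that $\ell_R(x)\ge cR^{-C}$. In the nonarithmetic case $\ell_R(x)$ is a positive constant. In the arithmetic case, the set $\{\ell_R=0\}$ is invariant and is locally a finite union of proper linear subspaces, so it does not contain $x$. An element of $\Lambda_x$ with $|\partial\xi|\le R$ and $|\hol\,\xi|\le1$ has coordinates of size $O(R)$. If the periods are algebraic, the bound then follows from Liouville's inequality. In both cases, Theorem \ref{thm:arcs} shows that the circle averages of a Lipschitz function $f$ converge with error $O(e^{-ct}\|f\|_\Lip)$.

Let $N(T)$ count the oriented saddle connections, or the oriented cylinders, of length at most $T$ on $x$. Let $\Phi(y)$ count those on $y$ whose holonomy lies in the triangle $\Delta:=\{|v_1|\le v_2\le1\}$. The triangle $a_{-t}\Delta$ has height $e^t$ and apex angle $\vartheta:=2\arctan(e^{-2t})$. Hence
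$$
\vartheta\,N(e^t)~\le~\int_0^{2\pi}\Phi(a_tr_\theta x)\,d\theta~\le~\vartheta\,N(e^t+e^{-t}).
$$
So it suffices to show that the circle averages of $\Phi$ converge exponentially fast.

By \cite[Theorem 5.1]{EMa} we have $\Phi\le CH^{17/16}$. By (\ref{eq:rec}) and (\ref{eq:circle}), the circle averages of $H^{9/8}$ are bounded, and therefore $H^{9/8}$ is also $m$-integrable. Put $\Phi_K:=\Phi\cdot\one_{\{H\le K\}}$. Replacing $\Phi$ by $\Phi_K$ changes the circle averages and the integral by $O(K^{-1/16})$.

Cover $\{H\le K\}$ by $K^C$ charts, and double their radii. By Lemma \ref{lem:charts}(b), at most $K^C$ homology classes are represented by a saddle connection or closed geodesic of length at most $3$ somewhere in a given chart. The function $\Phi_K$ is locally constant except where one of the following occurs:
\begin{itemize}
\item the period of one of these classes lies on the boundary of $\Delta$, or has length $1/K$;
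\item two of these periods are parallel, without being parallel throughout the chart.
\end{itemize}
These conditions confine the point to $K^C$ proper algebraic hypersurfaces of bounded degree in the coordinates $(h,z)$. The $\epsilon$-neighborhood of each has measure $O(\epsilon)$ \cite{Won}. So, for $\epsilon\le K^{-C}$, the points whose $\epsilon$-ball contains a discontinuity of $\Phi_K$ have measure at most $K^C\epsilon$.

Let $f^+$ and $f^-$ be the least majorant and the greatest minorant of $\Phi_K$ with Lipschitz constant $\epsilon^{-1}\sup\Phi_K$. They agree with $\Phi_K$ at all other points. Thus $\int(f^+-f^-)\,dm\le K^C\epsilon$ and $\|f^\pm\|_\Lip\le K^C/\epsilon$. The circle average of $\Phi$ therefore differs from $\int\Phi\,dm$ by
$$
O\big(K^{-1/16}+K^C\epsilon+K^C\epsilon^{-1}e^{-ct}\big).
$$
Take $\epsilon=e^{-ct/2}$, and let $K$ be a sufficiently small power of $e^t$. This proves Corollary \ref{cor:count}.

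\end{document}
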